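\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{theorem}

\theoremstyle{change}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theorembodyfont{\rmfamily}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nothing}[theorem]{}

\newcommand{\qed}{\nobreak\hfill$\square$}
\newenvironment{proof}{\noindent{\bf Proof}\ }{\qed\bigskip}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\br}{\mathrm{br}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Inn}{\mathrm{Inn}}
\newcommand{\kk}{\Bbbk}
\newcommand{\LL}{\mathbb{L}}
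\newcommand{\Out}{\mathrm{Out}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\ZZ}{\mathbb{Z}}

\title{Blocks with the same local structure are $p$-adically equivalent\footnote{{\bf MR Subject Classification:} 20C20, 19A22, 16E40. {\bf Keywords:} Blocks of finite groups; $p$-permutation equivalence; abelian defect group conjecture; fusion system; Hochschild cohomology.}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Two blocks $B$ and $C$ of finite groups can be $p$-permutation equivalent only if they have the same fusion system and the same K\"ulshammer--Puig classes. We prove a $p$-adic converse, for all blocks and all primes. If these local data agree then, for every $n$, there are $p$-permutation bimodules $M$ and $N$ with twisted diagonal vertices such that $M\otimes_C N\cong B\oplus U^{p^n}$ and $N\otimes_B M\cong C\oplus V^{p^n}$ for some bimodules $U$ and $V$. For odd $p$ there is also a $p$-permutation equivalence with coefficients in an unramified extension of $\ZZ_p$. In particular, Brou\'e's abelian defect group conjecture holds in this $p$-adic form, and this form extends to all controlled blocks. The proof combines a rigidity theorem for $p$-permutation bimodules, established here, with a count of such bimodules that rests on the recent proof of Alperin's weight conjecture. It follows that the local data of a block determine its Hochschild cohomology groups, its cyclic homology groups and its algebraic $K$-groups localized at $p$.
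\end{abstract}


\section{Introduction}\label{sec intro}

Let $\calO$ be a complete discrete valuation ring of characteristic $0$ whose residue field $F$ is algebraically closed of characteristic $p>0$. Let $G$ and $H$ be finite groups and let $B=\calO Gb$ and $C=\calO Hc$ be block algebras. We write $\WW$ for the completed maximal unramified extension of $\ZZ_p$ and $\LL$ for its field of fractions. All modules are finitely generated.

A $p$-subgroup of $G\times H$ is {\em twisted diagonal} if it meets $G\times 1$ and $1\times H$ trivially. We call a $(B,C)$-bimodule {\em diagonal} if it is a $p$-permutation $\calO[G\times H]$-module whose indecomposable summands have twisted diagonal vertices. The indecomposable diagonal bimodules give a finite basis of the split Grothendieck group $T^\Delta(B,C)$. Tensor products induce a composition $(\gamma,\delta)\mapsto\gamma\delta$ on these groups, and $\calO$-duals induce a map $\gamma\mapsto\gamma^\circ$ which reverses compositions. For a commutative ring $\kk$ we extend both operations linearly to $\kk T^\Delta(B,C):=\kk\otimes_\ZZ T^\Delta(B,C)$. Following Bouc and Y{\i}lmaz \cite{BY2022}, an element $\gamma\in\kk T^\Delta(B,C)$ is a {\em functorial equivalence over $\kk$} if
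\begin{equation*}
   \gamma\delta=[B]\quad\text{and}\quad\delta\gamma=[C]
\end{equation*}
for some $\delta\in\kk T^\Delta(C,B)$. If one can take $\delta=\gamma^\circ$, we call $\gamma$ a {\em $p$-permutation equivalence with coefficients in $\kk$}. For $\kk=\ZZ$ this is the notion studied by Boltje and Perepelitsky in \cite{BP2020}.

In \cite{Boltje2020}, Boltje expressed the Brou\'e invariant of a $p$-permutation equivalence, up to a sign, through local data of $B$ and $C$. He deduced refinements of the Alperin--McKay conjecture for blocks that admit such an equivalence with their Brauer correspondent. This leaves the problem of existence. Brou\'e's conjecture, in the splendid form due to Rickard (see \cite{Broue1990} and \cite{Rickard1996}), predicts an equivalence whenever the defect groups are abelian. More generally, one may ask how much of a block, seen through diagonal bimodules, is determined by its local data. We show that after localizing the coefficients at $p$ all of it is.

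\smallskip
The local data in question are the following. A $B$-Brauer pair $(Q,e)$ is {\em self-centralizing} if $Z(Q)$ is a defect group of the block $e$ of $FC_G(Q)$. Such a pair gives rise to a {\em local triple} $(Q,A,\kappa)$, where
\begin{equation*}
   A:=N_G(Q,e)/C_G(Q)\le\Aut(Q)\quad\text{and}\quad\kappa\in H^2(A/\Inn(Q),F^\times)
\end{equation*}
is the K\"ulshammer--Puig class, see \ref{noth KP}. Two triples are {\em isomorphic} if some isomorphism of the $p$-groups identifies the other two entries. The {\em local type} $\tau(B)$ is the multiset of isomorphism classes of triples obtained from the $G$-conjugacy classes of self-centralizing $B$-Brauer pairs.

These conjugacy classes correspond to the isomorphism classes of centric subgroups in the fusion system of $B$, see \cite[Part~IV]{AKO2011}. Thus $\tau(B)=\tau(C)$ whenever there is an isomorphism between the two fusion systems which matches the K\"ulshammer--Puig classes. By \cite[Sections~11 and 13]{BP2020}, every $p$-permutation equivalence provides such an isomorphism. Our main result goes in the opposite direction.

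\begin{theorem}\label{thm main}
Let $B$ and $C$ be block algebras with $\tau(B)=\tau(C)$.

\smallskip
{\rm (a)} For every $n\ge1$ there exist diagonal bimodules $M$, $N$, $U$, $V$ such that
\begin{equation}\label{eqn main}
   M\otimes_C N\cong B\oplus U^{p^n}\quad\text{and}\quad N\otimes_B M\cong C\oplus V^{p^n}
\end{equation}
as $(B,B)$-bimodules and $(C,C)$-bimodules, respectively. The exponents denote numbers of direct summands.

\smallskip
{\rm (b)} For any $M$ as in {\rm (a)}, the class $[M]$ is a functorial equivalence over $\ZZ_{(p)}$.

\smallskip
{\rm (c)} If $p$ is odd then there exists a $p$-permutation equivalence between $B$ and $C$ with coefficients in $\WW$.
\end{theorem}

The first case of the next corollary is a $p$-adic form of Brou\'e's conjecture. The second shows that in this form the defect groups need not be abelian.

\begin{corollary}\label{cor main}
The conclusions of Theorem~\ref{thm main} hold in each of the following cases.

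\smallskip
{\rm (a)} $B$ has an abelian defect group $D$, and $C$ is its Brauer correspondent in $N_G(D)$.

\smallskip
{\rm (b)} $B$ is controlled, i.e., $N_G(D,e)$ controls fusion for a maximal $B$-Brauer pair $(D,e)$, and $C$ is the Brauer correspondent of $B$ in $N_G(D)$.

\smallskip
{\rm (c)} $B$ and $C$ are the principal blocks of groups with isomorphic $p$-fusion systems.
\end{corollary}

\begin{proof}
In (a), the self-centralizing pairs of $B$, and those of $C$, are the conjugates of a common maximal pair $(D,e)$. This pair has the same centralizer and the same normalizer in both groups, so it yields the same triple.

In (b), the blocks have the same fusion system $\calF$ on $D$ and, as in (a), the same class $\kappa_D$. Let $Q\le D$ be $\calF$-centric and let $A$ be the stabilizer of $Q$ in $\Aut_\calF(D)$. The restriction map $A\to\Out_\calF(Q)$ is surjective because fusion is controlled. Its kernel is a $p$-group because $C_D(Q)\le Q$. Hence inflation $H^2(\Out_\calF(Q),F^\times)\to H^2(A,F^\times)$ is bijective. The K\"ulshammer--Puig classes of a block form a compatible family, which means that $\kappa_Q$ and $\kappa_D$ have the same pull-back to $A$, see \cite[Section~8.14]{Linckelmann2018}. So $\kappa_D$ determines $\kappa_Q$, for $B$ and for $C$ alike.

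In (c), Brauer's third main theorem identifies the fusion systems of the blocks with those of the groups. All K\"ulshammer--Puig classes are trivial, because the simple modules that define them are trivial modules.
\end{proof}

Theorem~\ref{thm main} is deduced from the following criterion. It says that the existence of a $p$-adic equivalence can be decided by counting bimodules.

\begin{theorem}\label{thm criterion}
For block algebras $B$ and $C$ the following are equivalent.
\begin{itemize}
\item[\rm (i)] The groups $T^\Delta(B,B)$, $T^\Delta(B,C)$ and $T^\Delta(C,C)$ have the same rank.
\item[\rm (ii)] $B$ and $C$ are functorially equivalent over some field of characteristic $0$.
\item[\rm (iii)] $B$ and $C$ are functorially equivalent over $\ZZ_{(p)}$.
\item[\rm (iv)] For every $n\ge1$ there exist diagonal bimodules satisfying {\rm (\ref{eqn main})}.
\end{itemize}
If $p$ is odd, they are also equivalent to the existence of a $p$-permutation equivalence between $B$ and $C$ with coefficients in $\WW$.
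\end{theorem}

Unlike an equivalence with coefficients in characteristic $0$, an equivalence over $\ZZ_{(p)}$ preserves $p$-torsion and invariants in characteristic $p$. We record some consequences. They were to be expected from Brou\'e's conjecture when the defect groups are abelian, but they hold for arbitrary defect groups.

\begin{theorem}\label{thm app}
Let $B$ and $C$ be block algebras with $\tau(B)=\tau(C)$, and let $i\ge 0$.

\smallskip
{\rm (a)} There are isomorphisms of $\calO$-modules
\begin{equation*}
   HH^i(B)\cong HH^i(C)\,,\quad HH_i(B)\cong HH_i(C)\,,\quad HC_i(B)\cong HC_i(C)\,.
\end{equation*}
The same holds over $F$ for the algebras $F\otimes_\calO B$ and $F\otimes_\calO C$.

\smallskip
{\rm (b)} One has $\ZZ_{(p)}\otimes K_i(B)\cong\ZZ_{(p)}\otimes K_i(C)$, and likewise for $F\otimes_\calO B$ and $F\otimes_\calO C$.

\smallskip
{\rm (c)} Let $Q$ be a finite $p$-group and $S$ an indecomposable $\calO Q$-module. Then $B$ and $C$ have the same number of isomorphism classes of indecomposable modules with a vertex-source pair isomorphic to $(Q,S)$.
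\end{theorem}

\begin{remark}\label{rem scope}
(a) Theorem~\ref{thm main} uses the numerical blockwise Alperin weight conjecture, which is proved in the preprint \cite{OpenAI2026}. It enters only through Equation~(\ref{eqn AWC}), applied to subgroups of $G\times G$, $G\times H$ and $H\times H$. Theorem~\ref{thm criterion} is independent of it. Some input of this strength is needed, since Corollary~\ref{cor main}(a) implies the weight conjecture for abelian defect groups.

\smallskip
(b) We do not obtain $p$-permutation equivalences with coefficients in $\ZZ$. Our equivalences therefore give no bijection between irreducible characters, and they prove neither Brou\'e's conjecture itself nor the refinements considered in \cite[Theorem~1.4]{Boltje2020}. In the generality of Theorem~\ref{thm main}, integral $p$-permutation equivalences do not exist. For $p=3$ the principal block of $\mathrm{PSU}_3(3)$ is controlled, but its centre over $F$ is not isomorphic to that of its Brauer correspondent \cite{BZ2017}. So there is not even a perfect isometry between these blocks. The example also shows that the isomorphisms in Theorem~\ref{thm app}(a) cannot always be chosen multiplicative.

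\smallskip
(c) The closest earlier results have coefficients in an algebraically closed field of characteristic $0$. Bouc and Y{\i}lmaz \cite{BY2022} proved that this theory is semisimple, a result we use. Y{\i}lmaz \cite{Yilmaz} showed that, for cyclic and some small defect groups, the equivalence class of a block depends only on its fusion system. Boltje, Bouc and Y{\i}lmaz \cite{BBY2025} reformulated the weight conjecture as an alternating sum identity in this theory. Counting weights through automizers and K\"ulshammer--Puig classes is a standard technique, see \cite{KLLS2019}, where it is also used to express the number of characters of a block in local terms. At the level of characters, integral equivalences for abelian defect groups and certain small inertial quotients go back to Puig and Usami, see for instance \cite{PU1993}.

\smallskip
(d) The passage from characteristic $0$ to $\ZZ_{(p)}$ is modelled on Swan's theorem that projective modules over a $p$-adic group ring are determined by their characters. The filtration we use is in the spirit of Webb's stratification of global Mackey functors \cite{Webb2010}. Its layers are the essential algebras studied in \cite{BY2022} and \cite{BY2024}; we prove what we need about them directly.
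\end{remark}

Section~\ref{sec rigidity} contains the rigidity theorem for the algebra of diagonal bimodules. In Section~\ref{sec counting} we compute the rank of $T^\Delta(B,C)$ from $\tau(B)$ and $\tau(C)$. Theorems~\ref{thm main} and \ref{thm criterion} are proved in Section~\ref{sec proof}, and Theorem~\ref{thm app} in Section~\ref{sec application}.


\section{The algebra of diagonal bimodules}\label{sec rigidity}

The aim of this section is Theorem~\ref{thm Swan}. We abbreviate $T^\Delta(\calO G,\calO H)$ to $T^\Delta(G,H)$. We identify the residue field of $\WW$ with the algebraic closure of $\FF_p$ in $F$. This identifies the roots of unity of $p'$-order in $\WW$, $F$ and $\calO$, and Brauer characters take values in $\WW$.

\begin{nothing}\label{noth Brauer construction} {\em The Brauer construction.}\quad
Let $X$ be a finite group and $P$ a $p$-subgroup of $X$. For a $p$-permutation $\calO X$-module $M$ we denote by $M(P)$ its Brauer construction, an $F[N_X(P)/P]$-module. We use the following facts from \cite{Broue1985}. If $M$ is indecomposable, then $M(P)\neq0$ if and only if $P$ lies in a vertex of $M$. The assignment $M\mapsto M(P)$ is a bijection between the isomorphism classes of indecomposable $p$-permutation $\calO X$-modules with vertex $P$ and those of indecomposable projective $F[N_X(P)/P]$-modules. For a central idempotent $a$ of $\calO X$ one has $(aM)(P)=\br_P(a)M(P)$, where $\br_P$ is the Brauer homomorphism.
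\end{nothing}

\begin{nothing}\label{noth products} {\em Subgroups of direct products.}\quad
For $U\le G\times H$, let $p_1(U)\le G$ and $p_2(U)\le H$ be the two projections, and put $k_1(U):=\{g\mid(g,1)\in U\}$ and $k_2(U):=\{h\mid(1,h)\in U\}$. Then $k_i(U)\trianglelefteq p_i(U)$ and
\begin{equation}\label{eqn Goursat}
   p_1(U)/k_1(U)\cong p_2(U)/k_2(U)\,.
\end{equation}
A finite group is {\em hypoelementary} if it has a normal Sylow $p$-subgroup with cyclic quotient. We call $U\le G\times H$ {\em admissible} if it is hypoelementary and its Sylow $p$-subgroup is twisted diagonal. In this case $k_1(U)$ and $k_2(U)$ are $p'$-groups. For any finite group $U$ we set $\widehat U:=\Hom(U,F^\times)$, and for $\lambda\in\widehat U$ we write $F_\lambda$ and $\calO_\lambda$ for the associated modules of rank one.
\end{nothing}

\begin{lemma}\label{lem span}
The $\WW$-module $\WW T^\Delta(G,H)$ is spanned by the classes of the modules $\Ind_U^{G\times H}(\calO_\lambda)$, where $U$ is admissible and $\lambda\in\widehat U$.
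\end{lemma}

\begin{proof}
First let $Y$ be any finite group. We claim that the modules $\Ind_Z^Y(F_\lambda)$, with $Z$ a cyclic $p'$-subgroup, span the free $\WW$-module on the indecomposable projective $FY$-modules. The projective cover of a simple module $V$ occurs in $\Ind_Z^Y(F_\lambda)$ with multiplicity $m(V,Z,\lambda)$, the multiplicity of $F_\lambda$ in the restriction of $V$ to $Z$. If the claim fails, Nakayama's lemma gives elements $a_V\in F$, not all zero, with $\sum_V a_Vm(V,Z,\lambda)=0$ for all $(Z,\lambda)$. Then $\sum_Va_V\mathrm{tr}(y,V)=0$ for all $p'$-elements $y\in Y$, and hence for all $y\in Y$. This contradicts the linear independence of the trace functions of the simple $FY$-modules.

Now put $X:=G\times H$ and let $M$ be an indecomposable diagonal bimodule with vertex $P$. We argue by induction on $|P|$. By the claim, applied to $Y:=N_X(P)/P$, we can write
\begin{equation*}
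   [M(P)]=\sum_j a_j\,[\Ind_{Z_j}^Y(F_{\lambda_j})]\quad\text{with } a_j\in\WW\,.
\end{equation*}
The preimage $U_j$ of $Z_j$ in $N_X(P)$ is admissible. Set $M_j:=\Ind_{U_j}^X(\calO_{\lambda_j})$. Its indecomposable summands have vertices contained in $P$. The cosets of $U_j$ fixed by $P$ are those contained in $N_X(P)$, so $M_j(P)\cong\Ind_{Z_j}^Y(F_{\lambda_j})$. By \ref{noth Brauer construction}, the element $[M]-\sum_ja_j[M_j]$ involves only modules whose vertices have order less than $|P|$.
\end{proof}

\begin{nothing}\label{noth Lambda} {\em The algebra $\Lambda$.}\quad
Fix $m\ge1$ and a set $\calG$ of representatives of the isomorphism classes of groups of order at most $m$. Composition makes
\begin{equation*}
   \Lambda:=\bigoplus_{G,H\in\calG}T^\Delta(G,H)
\end{equation*}
into a ring, free of finite rank over $\ZZ$; the product of non-composable elements is zero. Its identity is the sum of the orthogonal idempotents $1_G:=[\calO G]$. For $0\le n\le m$, let $I_n$ be the ideal of $\WW\Lambda$ generated by the $1_G$ with $|G|\le n$. Thus $I_0=0$ and $I_m=\WW\Lambda$, and a tensor product of two diagonal bimodules over a group of order at most $n$ has its class in $I_n$. For $n\ge1$ we set
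\begin{equation*}
   \epsilon_n:=\sum_{|G|=n}1_G\quad\text{and}\quad E_n:=\epsilon_n\,(\WW\Lambda/I_{n-1})\,\epsilon_n\,.
\end{equation*}
\end{nothing}

\begin{nothing}\label{noth reduced} {\em Reduced groups.}\quad
We call a hypoelementary group $G$ {\em reduced} if $O_{p'}(G)=1$. Let $G\in\calG$ be reduced, with Sylow $p$-subgroup $L$. For $\psi\in\Aut(G)$ and $\lambda\in\widehat G$, put
\begin{equation*}
   \Delta(\psi):=\{(\psi(g),g)\mid g\in G\}\quad\text{and}\quad
   M_{\psi,\lambda}:=\Ind_{\Delta(\psi)}^{G\times G}(\calO_\lambda)\,,
\end{equation*}
where $\lambda$ is evaluated on the second coordinate. The isomorphism class of $M_{\psi,\lambda}$ depends only on $\lambda$ and the image of $\psi$ in $\Out(G)$, and
\begin{equation*}
   [M_{\psi,\lambda}]\,[M_{\psi',\lambda'}]=[M_{\psi\psi',(\lambda\circ\psi')\lambda'}]\,.
\end{equation*}
With $\Pi_G:=\Out(G)\ltimes\widehat G$ we therefore obtain an algebra homomorphism
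\begin{equation*}
   \theta_G\colon\WW\Pi_G\to\WW T^\Delta(G,G)\,,\quad\psi\cdot\lambda\mapsto[M_{\psi,\lambda}]\,.
\end{equation*}
Since $G/L$ is a cyclic $p'$-group, $\WW\widehat G$ is the ring of all functions $G/L\to\WW$. Let $\eta_G\in\WW\widehat G$ be the characteristic function of the set of generators of $G/L$. It is a central idempotent of $\WW\Pi_G$.
\end{nothing}

\begin{proposition}\label{prop layers}
For $1\le n\le m$, the maps $\theta_G$ induce an isomorphism of $\WW$-algebras
\begin{equation*}
   \prod_G\WW\Pi_G\eta_G\cong E_n\,,
\end{equation*}
where $G$ runs through the reduced groups of order $n$ in $\calG$.
\end{proposition}

\begin{proof}
{\sc Step 1.}\quad Let $G$ be hypoelementary of order $n$ with $Z:=O_{p'}(G)\neq1$. We show that $1_G\in I_{n-1}$. The group $Z$ centralizes the Sylow $p$-subgroup of $G$ and lies in a cyclic complement. So $Z$ is central, and each $\zeta\in\widehat Z$ extends to some $\lambda\in\widehat G$. Let $e_\zeta\in\calO Z$ be the idempotent belonging to $\zeta$. The map $g\mapsto\lambda(g)\cdot gZ$ induces an algebra isomorphism $\calO Ge_\zeta\cong\calO[G/Z]$. Through it, $\calO[G/Z]$ becomes a diagonal bimodule for $(G,G/Z)$ and one for $(G/Z,G)$, and their tensor product over $G/Z$ is $\calO Ge_\zeta$. Hence $1_G=\sum_\zeta[\calO Ge_\zeta]\in I_{n-1}$.

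\smallskip
{\sc Step 2.}\quad Let $G,H\in\calG$ have order $n$, let $U\le G\times H$ be admissible, and suppose that $M:=\Ind_U^{G\times H}(\calO_\lambda)$ has its class outside $I_{n-1}$. With $G':=p_1(U)$ we have
\begin{equation}\label{eqn factor}
   M\cong\calO G\otimes_{\calO G'}\Ind_U^{G'\times H}(\calO_\lambda)\,.
\end{equation}
Therefore $p_1(U)=G$, and similarly $p_2(U)=H$. So $G$ and $H$ are hypoelementary, and they are reduced by Step~1. Their normal $p'$-subgroups $k_1(U)$ and $k_2(U)$ are then trivial, so $U$ is the graph of an isomorphism. Thus $G=H$ and $[M]\in\theta_G(\Pi_G)$. By Lemma~\ref{lem span}, the maps $\theta_G$ induce a surjection $\prod_G\WW\Pi_G\to E_n$.

\smallskip
{\sc Step 3.}\quad From now on $G\in\calG$ is reduced of order $n$, with Sylow $p$-subgroup $L$. The function $1-\eta_G$ is a sum of functions supported on proper subgroups $G'/L$ of $G/L$. As $[G:G']$ is invertible in $\WW$, it is a $\WW$-linear combination of characters $\Ind_{G'}^G(\mu)$ with $L\le G'<G$ and $\mu\in\widehat{G'}$. The image of such a character under $\theta_G$ is the class of the module induced from $\calO_\mu$ on the diagonal copy of $G'$ in $G\times G$. This class lies in $I_{n-1}$, as in (\ref{eqn factor}). Hence $\theta_G(1-\eta_G)\in I_{n-1}$, and $\prod_G\WW\Pi_G\eta_G\to E_n$ is surjective.

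\smallskip
{\sc Step 4.}\quad It remains to show that an element $x\in\WW\Pi_G\eta_G$ with $\theta_G(x)\in I_{n-1}$ is zero. Let $s$ be a generator of $G/L$. For a $p$-permutation $\calO G$-module $V$, let $\sigma_s(V)$ be the value at $s$ of the Brauer character of $V(L)$. If $V$ is induced from a $p$-permutation module of a proper subgroup $G'$, then $\sigma_s(V)=0$. Indeed, if $L\not\le G'$ then $V(L)=0$, and otherwise $V(L)$ is induced from the proper subgroup $G'/L$ of $\langle s\rangle$. For $\psi\in\Aut(G)$ define a linear form
\begin{equation*}
   \sigma_{\psi,s}\colon\WW T^\Delta(G,G)\to\WW
\end{equation*}
by restricting to $\Delta(\psi)$, identified with $G$ through the second coordinate, and applying $\sigma_s$.

The form $\sigma_{\psi,s}$ vanishes on $1_GI_{n-1}1_G$. To see this, note that by Lemma~\ref{lem span} the latter is spanned by the classes of modules
\begin{equation*}
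   \Ind_U^{G\times K}(\calO_\lambda)\otimes_{\calO K}N
\end{equation*}
with $|K|<n$, $U$ admissible and $N$ diagonal. If $p_1(U)=G$, then $k_1(U)=1$ because $G$ is reduced, and (\ref{eqn Goursat}) gives $|G|\le|K|$, which is false. So the displayed module is induced from a $p$-permutation module of $p_1(U)\times G$, where $p_1(U)<G$. By Mackey's formula, its restriction to $\Delta(\psi)$ is a sum of modules induced from proper subgroups, and $\sigma_s$ vanishes on these.

Next we evaluate $\sigma_{\psi,s}$ on $M_{\psi',\lambda}$. By Mackey's formula again, only the cosets $(g,1)\Delta(\psi')$ fixed by $\Delta(\psi)$ contribute, and each of them contributes $\lambda(s)$. Such a coset is fixed if and only if $\psi$ is $\psi'$ followed by conjugation with $g$. So there are $|Z(G)|$ of them if $\psi$ and $\psi'$ agree in $\Out(G)$, and none otherwise. Write $x=\sum_{\psi\in\Out(G)}\psi\cdot f_\psi$ with functions $f_\psi\colon G/L\to\WW$. We obtain
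\begin{equation*}
   0=\sigma_{\psi,s}(\theta_G(x))=|Z(G)|\cdot f_\psi(s)
\end{equation*}
for all $\psi$ and all generators $s$. Since $x=x\eta_G$, each $f_\psi$ is supported on the generators. Thus $x=0$.
\end{proof}

\begin{theorem}\label{thm Swan}
Let $J$ and $J'$ be projective $\WW\Lambda$-modules. If $\LL\otimes_\WW J\cong\LL\otimes_\WW J'$ as $\LL\Lambda$-modules, then $J\cong J'$.
\end{theorem}

\begin{proof}
Let $e$ be a primitive idempotent of $\WW\Lambda$. Define the {\em level} of $\WW\Lambda e$ to be the least $n$ with $e\in I_n$. As $e\WW\Lambda e$ is local, $e$ then lies in the ideal generated by a single $1_G$ with $|G|=n$. Hence $\WW\Lambda e$ is isomorphic to a direct summand of $\WW\Lambda1_G$. So every indecomposable projective module of level $n$ is isomorphic to one of the form $\WW\Lambda e$ with $e=\epsilon_ne\epsilon_n$.

Consider the additive functor
\begin{equation*}
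   \Phi_n(J):=\epsilon_n\,(J/I_{n-1}J)
\end{equation*}
from $\WW\Lambda$-modules to $E_n$-modules. It annihilates the indecomposable projective modules of level less than $n$. If $\WW\Lambda e$ has level $n$ and $e=\epsilon_ne\epsilon_n$, then the image $\bar e$ of $e$ in $E_n$ is a primitive idempotent and $\Phi_n(\WW\Lambda e)=E_n\bar e$. Suppose that $e'$ is a second such idempotent and $E_n\bar e\cong E_n\bar e'$. Then $\bar e$ and $\bar e'$ generate isomorphic $\WW\Lambda/I_{n-1}$-modules. So $\WW\Lambda e$ and $\WW\Lambda e'$ have the same simple quotient, and they are isomorphic.

By cancelling, we may assume that $J$ and $J'$ have no indecomposable summand in common. Suppose that $J\oplus J'\neq0$, and let $n$ be the largest level of an indecomposable summand of $J\oplus J'$. By the last paragraph, $\Phi_n(J)$ and $\Phi_n(J')$ are projective $E_n$-modules, not both zero, with no indecomposable summand in common. On the other hand, $\Phi_n$ commutes with extension of scalars, so these two modules become isomorphic over $\LL$. By Swan's theorem, projective modules over the group algebra $\WW\Pi$ of a finite group are isomorphic as soon as they become isomorphic over $\LL$, see \cite[Section~16.1]{Serre1977}. By Proposition~\ref{prop layers}, the same is true for $E_n$. This is a contradiction.
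\end{proof}


\section{Counting diagonal bimodules}\label{sec counting}

In this section we express the rank of $T^\Delta(B,C)$ through $\tau(B)$ and $\tau(C)$. For a finite-dimensional $F$-algebra $A$, let $l(A)$ be the number of isomorphism classes of simple $A$-modules, and let $z(A)$ be the number of those that are projective. A bar denotes the image of an element of a group algebra in the group algebra of a quotient.

\begin{nothing}\label{noth pairs} {\em Brauer pairs.}\quad
A Brauer pair $(P,e)$ of a finite group $X$ consists of a $p$-subgroup $P$ and a block idempotent $e$ of $FC_X(P)$. For a central idempotent $a$ of $\calO X$ or $FX$, it is an {\em $a$-pair} if $\br_P(a)e=e$. One writes $(P,e)\trianglelefteq(R,f)$ if $P\le R\le N_X(P,e)$ and $\br_R(e)f=f$. Given $(R,f)$ and $P\trianglelefteq R$, there is exactly one $e$ with $(P,e)\trianglelefteq(R,f)$, and $(P,e)$ is an $a$-pair if and only if $(R,f)$ is one. See \cite[Section~IV.2]{AKO2011}.

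We also use the following elementary fact. Let $Y_0\trianglelefteq Y$, and let $f$ be a central idempotent of $FY_0$ whose distinct $Y$-conjugates are pairwise orthogonal. If $\tilde f$ is their sum and $Y_f$ is the stabilizer of $f$, then $FY\tilde f$ is a full matrix algebra over $FY_ff$. In particular these two algebras have the same invariants $l$ and $z$.
\end{nothing}

\begin{nothing}\label{noth AWC} {\em The weight theorem.}\quad
A {\em weight} of a finite group $N$ is a pair $(R,V)$, where $R$ is a $p$-subgroup and $V$ is a simple projective $F[N_N(R)/R]$-module, taken up to isomorphism. It belongs to a block idempotent $e$ of $FN$ if $\br_R(e)$ acts as the identity on $V$. The main theorem of \cite{OpenAI2026} states that $l(FNe)$ equals the number of $N$-conjugacy classes of weights belonging to $e$. By \ref{noth pairs}, this gives
\begin{equation}\label{eqn AWC}
   l(FNe)=\sum_{(R,f)}z\bigl(F[N_N(R,f)/R]\bar f\bigr)
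\end{equation}
for every central idempotent $e$ of $FN$, where $(R,f)$ runs through representatives of the $N$-conjugacy classes of $e$-pairs.

Only subgroups $R$ containing $O_p(N)$ contribute to this sum. For any other $R$, the group $N_N(R)/R$ has the non-trivial normal $p$-subgroup $N_{O_p(N)R}(R)/R$, and so it has no simple projective module.
\end{nothing}

\begin{nothing}\label{noth KP} {\em K\"ulshammer--Puig classes.}\quad
Let $Y_0\trianglelefteq Y$ and let $V$ be a $Y$-stable simple projective $FY_0$-module, with block idempotent $f$. Then $V$ extends to a projective representation of $Y$ whose factor set is inflated from $Y/Y_0$. If $\kappa\in H^2(Y/Y_0,F^\times)$ is the inverse of the class of this factor set, Clifford theory gives
\begin{equation}\label{eqn Clifford}
   FYf\cong\End_F(V)\otimes_F F_\kappa[Y/Y_0]\,,
\end{equation}
where $F_\kappa$ denotes the twisted group algebra.

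For a Brauer pair $(Q,e)$ of $G$, the image $\bar e$ is a block idempotent of the group algebra of $QC_G(Q)/Q\cong C_G(Q)/Z(Q)$. It has defect zero if and only if $(Q,e)$ is self-centralizing. In that case we apply the above to $Y=N_G(Q,e)/Q$, to $Y_0=QC_G(Q)/Q$ and to the unique simple module of $\bar e$. The resulting class is the K\"ulshammer--Puig class of $(Q,e)$, see \cite[Section~8.14]{Linckelmann2018}.
\end{nothing}

\begin{lemma}\label{lem triples}
Let $X$ be a finite group, $a$ a central idempotent of $\calO X$, and $\mathcal S$ a set of $p$-subgroups of $X$ which is closed under conjugation. The number of isomorphism classes of indecomposable $p$-permutation $\calO Xa$-modules with a vertex in $\mathcal S$ equals
\begin{equation}\label{eqn triples}
   \sum_{(P,R,f)}z\bigl(F\bigl[(N_X(R,f)\cap N_X(P))/R\bigr]\bar f\,\bigr)\,.
\end{equation}
Here $(P,R,f)$ runs through representatives of the $X$-conjugacy classes of triples in which $(R,f)$ is a self-centralizing $a$-pair and $P\in\mathcal S$ is a normal subgroup of $R$.
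\end{lemma}

\begin{proof}
By \ref{noth Brauer construction}, the number of such modules with a given vertex $P$ is $l(FN_X(P)\br_P(a))$; note that $P$ acts trivially on the simple $FN_X(P)$-modules. By \ref{noth pairs}, the total number is
\begin{equation*}
   \sum_{(P,e)}l(FN_X(P,e)e)\,,
\end{equation*}
summed over the $X$-classes of $a$-pairs $(P,e)$ with $P\in\mathcal S$.

We apply (\ref{eqn AWC}) to $N:=N_X(P,e)$ and $e$. Since $P\trianglelefteq N$, we need only consider subgroups $R\le N$ containing $P$. For these, $C_N(R)=C_X(R)$. So the relevant $e$-pairs of $N$ are precisely the Brauer pairs $(R,f)$ of $X$ with $(P,e)\trianglelefteq(R,f)$. The idempotent $e$ is determined by $(P,R,f)$, and hence $N_N(R,f)=N_X(R,f)\cap N_X(P)$. We obtain the sum (\ref{eqn triples}), but so far taken over all $a$-pairs $(R,f)$.

Suppose that the term indexed by $(P,R,f)$ is non-zero. Restrict a simple projective module counted by this term to the normal subgroup $RC_X(R)/R$. The result is a non-zero semisimple projective module in the block $\bar f$. So $\bar f$ has defect zero, and $(R,f)$ is self-centralizing.
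\end{proof}

\begin{nothing}\label{noth omega} {\em A pairing of local triples.}\quad
Let $t_1=(Q_1,A_1,\kappa_1)$ and $t_2=(Q_2,A_2,\kappa_2)$ be local triples. Let $\Omega(t_1,t_2)$ be the set of pairs $(P,R)$ of subgroups of $Q_1\times Q_2$ such that
\begin{itemize}
\item[(i)] $p_1(R)=Q_1$, $p_2(R)=Q_2$ and $Z(Q_1)\times Z(Q_2)\le R$;
\item[(ii)] $P$ is a twisted diagonal normal subgroup of $R$.
\end{itemize}
The group $A_1\times A_2$ acts on $\Omega(t_1,t_2)$. The image of $R$ in $A_1\times A_2$ is a normal subgroup of the stabilizer of $(P,R)$. We denote the quotient by $A_{P,R}$. Let $\kappa_{P,R}$ be the pull-back of $\kappa_1\times\kappa_2^{-1}$ along the natural homomorphism
\begin{equation*}
   A_{P,R}\to A_1/\Inn(Q_1)\times A_2/\Inn(Q_2)\,.
\end{equation*}
We set
\begin{equation*}
   \omega(t_1,t_2):=\sum_{(P,R)}z\bigl(F_{\kappa_{P,R}}[A_{P,R}]\bigr)\,,
\end{equation*}
where $(P,R)$ runs through representatives of the orbits of $A_1\times A_2$. This integer depends only on the isomorphism classes of $t_1$ and $t_2$.
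\end{nothing}

\begin{theorem}\label{thm rank}
For any two block algebras $B$ and $C$ one has
\begin{equation*}
   \rk_\ZZ\,T^\Delta(B,C)=\sum_{t_1\in\tau(B)}\ \sum_{t_2\in\tau(C)}\omega(t_1,t_2)\,.
\end{equation*}
\end{theorem}

\begin{proof}
We apply Lemma~\ref{lem triples} to $X:=G\times H$, to the set $\mathcal S$ of twisted diagonal subgroups, and to $a:=b\otimes c^*$. Here $*$ is the linear extension of inversion.

Let $R$ be a $p$-subgroup of $X$ and put $Q_i:=p_i(R)$. Then
\begin{equation*}
   C_X(R)=C_G(Q_1)\times C_H(Q_2)\quad\text{and}\quad Z(R)=R\cap(Z(Q_1)\times Z(Q_2))\,.
\end{equation*}
So the $a$-pairs with first entry $R$ are the pairs $(R,f_1\otimes f_2^*)$, where $(Q_1,f_1)$ is a $b$-pair and $(Q_2,f_2)$ is a $c$-pair. The defect groups of $f:=f_1\otimes f_2^*$ are the products $D_1\times D_2$ of defect groups of $f_1$ and $f_2$, and $Z(Q_i)\le D_i$. Hence $(R,f)$ is self-centralizing if and only if both pairs $(Q_i,f_i)$ are self-centralizing and $Z(Q_1)\times Z(Q_2)\le R$.

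Thus the triples of Lemma~\ref{lem triples} map $X$-equivariantly to pairs $((Q_1,f_1),(Q_2,f_2))$ of self-centralizing Brauer pairs of $B$ and $C$. Fix such a pair, with local triples $t_i=(Q_i,A_i,\kappa_i)$, and put $N_1:=N_G(Q_1,f_1)$ and $N_2:=N_H(Q_2,f_2)$. The fibre over it is $\Omega(t_1,t_2)$, and its stabilizer $N_1\times N_2$ acts on the fibre through $A_1\times A_2$. It now suffices to show that the term of (\ref{eqn triples}) indexed by $(P,R)\in\Omega(t_1,t_2)$ equals $z(F_{\kappa_{P,R}}[A_{P,R}])$.

The group $S:=N_X(R,f)\cap N_X(P)$ is the stabilizer of $(P,R)$ in $N_1\times N_2$. Therefore $S/RC_X(R)\cong A_{P,R}$. Let $V_i$ be the simple module of $f_i$, and let $\rho_i$ be a projective representation of $N_i/Q_i$ which extends $V_i$ as in \ref{noth KP}. Since $Z(R)=Z(Q_1)\times Z(Q_2)$, the module $V_1\otimes_F V_2^*$ is the simple projective module of $RC_X(R)/R$ in the block $\bar f$. Pull back the tensor product of $\rho_1$ with the contragredient of $\rho_2$ along
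\begin{equation*}
   S/R\to N_1/Q_1\times N_2/Q_2\,.
\end{equation*}
We obtain a projective representation of $S/R$ which extends $V_1\otimes_FV_2^*$. Its factor set is inflated from $A_{P,R}$, where it has class $\kappa_{P,R}^{-1}$. By (\ref{eqn Clifford}), the algebra $F[S/R]\bar f$ is a full matrix algebra over $F_{\kappa_{P,R}}[A_{P,R}]$, as required.
\end{proof}


\section{Proof of Theorems~\ref{thm main} and \ref{thm criterion}}\label{sec proof}

We form the ring $\Lambda$ of \ref{noth Lambda} with $m\ge|G|,|H|$. Replacing the groups by isomorphic ones, we may assume that $G,H\in\calG$. Then $[B]$ and $[C]$ are idempotents of $\Lambda$ and $[B]\Lambda[C]=T^\Delta(B,C)$. So a functorial equivalence over $\kk$ is the same as an isomorphism of left $\kk\Lambda$-modules
\begin{equation}\label{eqn iso}
   \kk\Lambda[B]\cong\kk\Lambda[C]\,,
\end{equation}
given by right multiplication.

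Let $\FF$ be an algebraically closed field of characteristic $0$. Consider the category whose objects are the finite groups and whose morphism spaces are the spaces $\FF T^\Delta(G,H)$. Bouc and Y{\i}lmaz proved in \cite{BY2022} that the linear functors from this category to $\FF$-vector spaces form a semisimple category. They work with bimodules over $F$, which makes no difference because $p$-permutation modules lift uniquely to $\calO$. By Yoneda's lemma, the finite-dimensional algebra $\FF\Lambda$ is opposite to the endomorphism algebra of a sum of representable functors. Hence $\FF\Lambda$ is semisimple.

\bigskip
\begin{proof} {\em of Theorem~\ref{thm criterion}.}\quad
(i) $\Rightarrow$ (iv): Let $\FF$ be an algebraic closure of $\LL$. For a simple $\FF\Lambda$-module $V$, let $m_V$ and $n_V$ be its multiplicities in $\FF\Lambda[B]$ and $\FF\Lambda[C]$. Since $\FF\Lambda$ is semisimple,
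\begin{equation*}
   \sum_V(m_V-n_V)^2=\rk_\ZZ T^\Delta(B,B)-2\,\rk_\ZZ T^\Delta(B,C)+\rk_\ZZ T^\Delta(C,C)=0\,.
\end{equation*}
So (\ref{eqn iso}) holds for $\kk=\FF$, and by the Noether--Deuring theorem it holds for $\kk=\LL$. By Theorem~\ref{thm Swan} it holds for $\kk=\WW$. Reducing modulo $p$ and using the Noether--Deuring theorem again, we obtain it for $\kk=\FF_p$. As both modules are projective, it then holds for $\kk=\ZZ_p$.

Thus there are $\gamma\in\ZZ_pT^\Delta(B,C)$ and $\delta\in\ZZ_pT^\Delta(C,B)$ with $\gamma\delta=[B]$ and $\delta\gamma=[C]$. Replace their coefficients, in the bases of indecomposable bimodules, by non-negative integers congruent to them modulo $p^n$. This gives diagonal bimodules $M$ and $N$ with $[M][N]\equiv[B]$ and $[N][M]\equiv[C]$ modulo $p^n$. The multiplicity of the indecomposable bimodule $B$ in $M\otimes_CN$ is therefore a non-negative integer congruent to $1$ modulo $p^n$, and all other multiplicities are divisible by $p^n$. This is the first isomorphism in (\ref{eqn main}). The second is obtained in the same way.

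\smallskip
(iv) $\Rightarrow$ (iii): Let $M$ and $N$ satisfy (\ref{eqn main}) for some $n\ge1$. The Jacobson radical of $\ZZ_{(p)}T^\Delta(B,B)$ contains $p$, so $[M][N]=[B]+p^n[U]$ is a unit of this ring. Similarly, $[N][M]$ is a unit of $\ZZ_{(p)}T^\Delta(C,C)$. Hence $[M]$ has both a right and a left inverse over $\ZZ_{(p)}$, and it is a functorial equivalence over $\ZZ_{(p)}$.

\smallskip
(iii) $\Rightarrow$ (ii) $\Rightarrow$ (i): The first implication is extension of scalars. For the second, note that composition with a functorial equivalence over a field $\kk$ identifies $\kk T^\Delta(B,C)$ with both $\kk T^\Delta(B,B)$ and $\kk T^\Delta(C,C)$.

\smallskip
Finally, let $p$ be odd. A $p$-permutation equivalence with coefficients in $\WW$ yields (ii). Conversely, assume (iii) and let $\gamma$ be a functorial equivalence over $\WW$. Then $x:=\gamma^\circ\gamma$ is a unit of $\WW T^\Delta(C,C)$ with $x^\circ=x$. By the Cayley--Hamilton theorem, $x$ is a unit of the commutative subalgebra $\WW[x]$. This subalgebra is a finite product of complete local rings whose residue fields are algebraically closed of odd characteristic. By Hensel's lemma it contains a unit $u$ with $u^2=x$. As $u$ is a polynomial in $x$, we have $u^\circ=u$. The invertible element $\gamma_1:=\gamma u^{-1}$ satisfies
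\begin{equation*}
   \gamma_1^\circ\gamma_1=u^{-1}xu^{-1}=[C]\,.
\end{equation*}
So $\gamma_1^\circ$ is the inverse of $\gamma_1$, and also $\gamma_1\gamma_1^\circ=[B]$.
\end{proof}

\begin{proof} {\em of Theorem~\ref{thm main}.}\quad
If $\tau(B)=\tau(C)$, Theorem~\ref{thm rank} gives the same value for the three ranks in Theorem~\ref{thm criterion}(i). Parts (a) and (c) now follow from that theorem. Part (b) was shown in the proof of (iv) $\Rightarrow$ (iii).
\end{proof}

\begin{remark}\label{rem additive}
The formula in Theorem~\ref{thm rank} is additive in both local types. The proofs above therefore also apply to finite direct products of block algebras, if the local type of a product is taken to be the union of the local types of its factors. One replaces the two modules in (\ref{eqn iso}) by the corresponding direct sums.

For example, let $p=2$ and let $B_0$ be the principal block of $\mathrm{GL}_3(2)$. The two Klein four subgroups of a Sylow subgroup $D_8$ have automizers $(S_3,S_3)$ in $\mathrm{GL}_3(2)$, $(S_3,C_2)$ in $S_4$, and $(C_2,C_2)$ in $D_8$. The other centric subgroups have the same automizers in all three groups. So $B_0\times\calO D_8$ and $\calO S_4\times\calO S_4$ are functorially equivalent over $\ZZ_{(2)}$. On the dimensions of $HH^1$ over $F$ this gives the identity $3+9=6+6$.
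\end{remark}


\section{Proof of Theorem~\ref{thm app}}\label{sec application}

Suppose that to each block algebra $B$ we have assigned a $\ZZ_{(p)}$-module $\Theta(B)$, and to each diagonal $(B,C)$-bimodule $M$ a homomorphism $\Theta(M)\colon\Theta(C)\to\Theta(B)$. Suppose further that $\Theta(M)$ depends only on the isomorphism class of $M$, that the regular bimodule induces the identity, and that
\begin{equation*}
   \Theta(M\oplus M')=\Theta(M)+\Theta(M')\quad\text{and}\quad
   \Theta(M\otimes_CN)=\Theta(M)\circ\Theta(N)\,.
\end{equation*}
We call such a $\Theta$ an {\em additive invariant}. It extends linearly to the groups $\ZZ_{(p)}T^\Delta(B,C)$. So, if $\tau(B)=\tau(C)$, Theorem~\ref{thm main}(b) provides a bimodule $M$ for which $\Theta(M)$ is an isomorphism.

\bigskip
\begin{proof} {\em of Theorem~\ref{thm app}(a) and (b).}\quad
Diagonal bimodules are projective as left and as right modules. Block algebras are symmetric, and we use their standard symmetrizing forms. The transfer maps of \cite[Section~2]{Linckelmann1999} make $HH^i$ an additive invariant. The same is true for $HH_i$ and $HC_i$, by the functoriality of the mixed complex with respect to bimodules, see \cite[Section~2]{Keller1998}. In all three cases the maps are $\calO$-linear. The functor $M\otimes_C-$ is an additive functor between the categories of projective modules, and this makes $\ZZ_{(p)}\otimes K_i$ an additive invariant. Since $F\otimes_\calO-$ commutes with direct sums and tensor products of bimodules, the same arguments apply over $F$.
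\end{proof}

\begin{proof} {\em of Theorem~\ref{thm app}(c).}\quad
Consider pairs $(Q,S)$ consisting of a finite $p$-group and an indecomposable $\calO Q$-module. Write $(Q',S')\preceq(Q,S)$ if $S'$ is isomorphic to a direct summand of the restriction of $S$ along an injective homomorphism $Q'\to Q$. This is a partial order on isomorphism classes of pairs, and only finitely many classes lie below a given one. Let $\Theta_{Q,S}(B)$ be the free $\ZZ_{(p)}$-module on the isomorphism classes of indecomposable $B$-modules with a vertex-source pair $\preceq(Q,S)$. It has finite rank, since every such module is a summand of one of finitely many induced modules.

Let $M$ be an indecomposable diagonal $(B,C)$-bimodule with vertex $P$, and let $L$ be an indecomposable $C$-module with vertex-source pair $(Q',S')$. Then $M\otimes_CL$ is a direct summand of
\begin{equation*}
   \Ind_P^{G\times H}(\calO)\otimes_{\calO H}\Ind_{Q'}^H(S')\,.
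\end{equation*}
Since $P$ is twisted diagonal, Bouc's formula (\cite{Bouc2010}, see also \cite[Section~3]{Boltje2020}) writes this as a direct sum of modules $\Ind_{Q''}^G(S'')$, where $S''$ is the restriction of $S'$ along an injective homomorphism $Q''\to Q'$. Hence every indecomposable summand of $M\otimes_CL$ has a vertex-source pair $\preceq(Q',S')$.

So $\Theta_{Q,S}$ is an additive invariant, and $\Theta_{Q,S}(B)$ and $\Theta_{Q,S}(C)$ have the same rank for every pair $(Q,S)$. The assertion follows by induction along $\preceq$.
\end{proof}


\end{document}
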